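\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{topsep=0ex,itemsep=0.5ex,parsep=0ex}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ANdim}{ANdim}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\NN}{\mathbb{N}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{\bf Graphs Excluding a Fat Minor\\ have Assouad--Nagata Dimension at most 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Distel and Liu independently proved that proper minor-closed classes of graphs have Assouad--Nagata dimension at most 2. Fat minors are the large-scale version of minors, and Hickingbotham, Illingworth, Micek and Walczak recently showed that excluding $H$ as a fat minor bounds the dimension by $2^{|V(H)|}-1$. We lower this bound to 2 for every $H$, and to 1 for planar $H$. Both values are optimal. This answers a question of Bonamy et al., and proves two conjectures of Georgakopoulos and Papasoglu for locally finite graphs. The same bounds follow for excluded induced minors.
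\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{8pt}

\section{Introduction}

The asymptotic dimension of a class of metric spaces \cite{Gromov}, written $\asdim$, records how many colours are needed to break its members into bounded, well-separated pieces. The Assouad--Nagata dimension, written $\ANdim$, also asks that the diameter of the pieces be linear in their separation. Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott \cite{Bonamy} determined the asymptotic dimension of minor-closed classes. Distel \cite{Distel} and Liu \cite{Liu} strengthened their result as follows.

\begin{theorem}[\cite{Distel,Liu}]\label{minor}
A proper minor-closed class of graphs has Assouad--Nagata dimension at most 2. The dimension is at most 1 exactly when the class has bounded treewidth.
\end{theorem}

The conclusion of Theorem~\ref{minor} concerns large-scale geometry, while its hypothesis can be destroyed by a small local change. The natural large-scale hypothesis is to exclude a \emph{fat} minor, that is, a minor whose parts are far from each other (see Section~\ref{secfat}). Let $\cF(H,q)$ be the class of finite graphs with no $q$-fat $H$-minor. It contains all $H$-minor-free graphs, and in general much more: Albrechtsen and Davies \cite{AD} showed that, even for planar $H$, its members need not be uniformly quasi-isometric to the graphs of any proper minor-closed class.

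Bonamy et al.\ \cite{Bonamy} asked whether $\asdim(\cF(H,q))$ is at most an absolute constant. Georgakopoulos and Papasoglu \cite{GP} made two related conjectures. Their \emph{coarse Hadwiger conjecture} says that excluding a fat $K_{n+1}$ forces Assouad--Nagata dimension at most $n-1$. The second says that excluding a fat grid forces asymptotic dimension at most 1. The latter conclusion is known for some particular planar graphs, such as $K_{2,t}$ \cite{Bonamy} and disjoint unions of triangles \cite{ABBD}. To our knowledge, the best general bound is the recent one of Hickingbotham, Illingworth, Micek and Walczak.

\begin{theorem}[\cite{HIMW}]\label{finite}
For every graph $H$ and every $q\in\NN$, $\ANdim(\cF(H,q))\leq 2^{|V(H)|}-1$.
\end{theorem}

We show that both halves of Theorem~\ref{minor} hold for fat minors.

\begin{theorem}\label{main}
For every graph $H$ and every $q\in\NN$,
\begin{enumerate}[(a)]
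\item $\ANdim(\cF(H,q))\leq 2$; and
\item $\ANdim(\cF(H,q))\leq 1$ if and only if $H$ is planar.
\end{enumerate}
\end{theorem}

The upper bounds come from the next statement, which covers weighted graphs, locally finite graphs and complete Riemannian manifolds. Colourings are defined in Section~\ref{seccol}.

\begin{theorem}\label{spaces}
For every graph $H$ there is a constant $c$ with the following property. Let $r\geq q>0$, and let $X$ be a proper geodesic metric space with no $q$-fat $H$-minor. Then $X$ has a $(3,r,cr)$-colouring. If $H$ is planar, then $X$ has a $(2,r,cr)$-colouring.
\end{theorem}

In particular, both conjectures hold for locally finite graphs. We do not treat spaces that fail to be proper, and we make no attempt to optimise $c$.

\begin{corollary}\label{hadwiger}
Let $n\geq1$, and let $G$ be a locally finite graph with no $q$-fat $K_{n+1}$-minor for some $q$. Then $\ANdim(G)\leq\min(n-1,2)$.
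\end{corollary}

\begin{corollary}\label{induced}
The class of graphs with no induced $H$-minor has Assouad--Nagata dimension at most 2, and at most 1 if $H$ is planar.
\end{corollary}

Region intersection graphs over $K_t$-minor-free graphs exclude the $1$-subdivision of $K_t$ as an induced minor \cite{Lee}, so they also have dimension at most 2. Abrishami et al.\ \cite{Abrishami} had bounded their asymptotic dimension by $2^{t-2}-1$.

Our proofs start from the finiteness of the dimension given by Theorem~\ref{finite}. Section~\ref{secrelabel} adapts the classical description of covering dimension by inessential maps \cite{HW}: to reach $k$ colours, it is enough to remove the places where $k+1$ given labels meet. For (a), the main new idea is to apply Theorem~\ref{finite} to an auxiliary graph in which certain connected sets have been made into cliques. These sets come from drawing the dual graph of a finely triangulated high-dimensional simplex inside a tetrahedron, a construction suggested by the dimension-raising monotone maps on $3$-manifolds \cite{Walsh}. The door-counting proof of Sperner's lemma then turns a colouring of the auxiliary graph into the required relabelling. The drawing needs three dimensions, which explains the value 2. For (b) we use nested annuli, as in \cite{KPR,FP}. The new step there is to grow a connected set alternately from the two sides of a separator. We do not use the Graph Minor Structure Theorem.

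\subsection{Basic definitions}

Let $\NN:=\{1,2,\dots\}$. Graphs are finite, simple and unweighted unless we say otherwise. A set of vertices is \emph{connected} if it is nonempty and induces a connected subgraph. We write $\dist_G$ for distance in $G$, and $N_G^r(S)$ for the set of vertices at distance at most $r$ from $S$, omitting the subscript when $G$ is clear. The distance to the empty set, or between different components, is $\infty$. The \emph{weak diameter} of $S\subseteq V(G)$ is the largest distance in $G$ between two vertices of $S$. A metric space is \emph{proper} if its closed balls are compact.

\subsection{Colourings and dimension}\label{seccol}

We use the formulation of dimension from \cite{Distel}. An \emph{$r$-walk} in a graph or metric space is a finite sequence of points in which consecutive points are at distance at most $r$. An \emph{$(m,r,d)$-colouring} is a colouring of the points with $m$ colours such that the ends of every monochromatic $r$-walk are at distance at most $d$. A class $\cG$ has $\asdim(\cG)\leq n$ if there is a function $f$ such that every member of $\cG$ has an $(n+1,r,f(r))$-colouring for every $r>0$. It has $\ANdim(\cG)\leq n$ if $f$ can be taken of the form $f(r)=cr$. The dimension of one space is that of the class containing only it.

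\subsection{Fat minors}\label{secfat}

Let $X$ be a graph or a geodesic space, and let $q>0$. A \emph{$q$-fat model} of $H$ in $X$ is a family $(X_a:a\in V(H)\cup E(H))$ of connected sets (path-connected, in the case of a space) such that:
\begin{enumerate}[(a)]
\item $X_v\cap X_e\neq\emptyset$ whenever $v$ is an end of $e$; and
\item $\dist(X_a,X_b)\geq q$ for every other pair of distinct $a,b$.
\end{enumerate}
If such a model exists, then $H$ is a \emph{$q$-fat minor} of $X$. The sets $X_v$ with $v\in V(H)$ are the \emph{branch sets}. Each $X_{uv}$ may be replaced by a minimal path from $X_u$ to $X_v$ inside it, which gives the other common form of the definition. Merging sets along a minor model shows that a minor of a $q$-fat minor is a $q$-fat minor.

\section{Relabelling}\label{secrelabel}

A \emph{labelling} of a graph $G$ is any function $\ell$ on $V(G)$. A labelling $\ell'$ is an \emph{$R$-shift} of $\ell$ if $\ell'(x)\in\ell(N^R(x))$ for every vertex $x$. An $R'$-shift of an $R$-shift is an $(R+R')$-shift.

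A class $\cG$ is \emph{$k$-reducible} if for every $r\in\NN$ there is $R=R(r)\in\NN$ such that, for each $G\in\cG$, every labelling $\ell:V(G)\to\{0,\dots,k\}$ has an $R$-shift $\ell'$ with $|\ell'(N^r(x))|\leq k$ for all $x$.

\begin{proposition}\label{reduce}
If $\cG$ is $k$-reducible and $\asdim(\cG)<\infty$, then $\asdim(\cG)\leq k-1$.
\end{proposition}

\begin{proof}
Fix $n>\max(k,\asdim(\cG))$, and let $G\in\cG$.

\textbf{Claim:} Let $\ell$ be a labelling of $G$, and let $I$ be a set of $k+1$ labels. Then $\ell$ has a $2R(r)$-shift in which no ball $N^r(x)$ carries all labels of $I$.

Let $U:=\ell^{-1}(I)$. Give each vertex the label of a nearest vertex of $U$, or any label of $I$ if its component misses $U$. Apply $k$-reducibility to this labelling. Use the result on $U$, and keep $\ell$ outside $U$. The new label of $x\in U$ is the old label of a vertex of $U$ nearest to some $y\in N^{R(r)}(x)$. That vertex is within distance $R(r)$ of $y$, which proves the claim.

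Now fix $r\in\NN$, and let $I_1,\dots,I_p$ be the $(k+1)$-subsets of $\{1,\dots,n\}$. Define $r_p,\dots,r_1$, in this order, and then $\rho$ by
\[
r_i:=kr+\sum_{j>i}2R(r_j),\qquad \rho:=\sum_{j=1}^p 2R(r_j).
\]
Let $\ell_0:V(G)\to\{1,\dots,n\}$ be an $(n,2(kr+\rho)+r,d)$-colouring, where $d$ does not depend on $G$. Obtain $\ell_i$ from $\ell_{i-1}$ by applying the claim with $I_i$ and $r_i$. Then $\ell:=\ell_p$ is a $\rho$-shift of $\ell_0$. For every $x$ and $i$, the set $\ell(N^{kr}(x))\subseteq\ell_i(N^{r_i}(x))$ omits a label of $I_i$. Hence $|\ell(N^{kr}(x))|\leq k$.

The $k+1$ sets $S_j(x):=\ell(N^{jr}(x))$, for $0\leq j\leq k$, are nested and have sizes between $1$ and $k$. Choose $j(x)<k$ with $S_{j(x)}(x)=S_{j(x)+1}(x)$, call this set $S(x)$, and colour $x$ by $|S(x)|$. If $\dist(x,y)\leq r$ and $j(x)\leq j(y)$, then $S(x)\subseteq S_{j(y)+1}(y)=S(y)$. Thus $S$ is constant along any monochromatic $r$-walk. Pick a label $i$ in this constant set. Each vertex of the walk is within distance $kr+\rho$ of a vertex with $\ell_0$-colour $i$, and these vertices form a $(2(kr+\rho)+r)$-walk. So we have a $(k,r,d+2(kr+\rho))$-colouring of $G$.
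\end{proof}

\section{Colourings from Sperner's Lemma}

For a class $\cG$, let $\cG^*$ consist of all graphs obtained from some $G\in\cG$ by choosing any family of connected sets of $G$ and adding edges to make each of them a clique. The chosen sets may overlap. Note that $\cG\subseteq\cG^*$. This section proves two statements.

\begin{theorem}\label{selfimprove}
For every class of graphs $\cG$, if $\asdim(\cG^*)<\infty$, then $\asdim(\cG)\leq2$.
\end{theorem}

\begin{corollary}\label{asdim2}
For every graph $H$ and every $q\in\NN$, $\asdim(\cF(H,q))\leq2$.
\end{corollary}

\begin{proof}
Let $G^*$ be obtained from $G$ as above. For a connected set $Z$ of $G^*$, let $Z'$ be the union of $Z$ and all chosen sets that meet $Z$. Then $Z'$ is connected in $G$, and $Z\subseteq Z'\subseteq N^1_{G^*}(Z)$. Since $\dist_G\geq\dist_{G^*}$, this operation turns a $(q+2)$-fat model in $G^*$ into a $q$-fat model in $G$. So $\cF(H,q)^*\subseteq\cF(H,q+2)$, and Theorems~\ref{finite} and~\ref{selfimprove} apply.
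\end{proof}

The proof of Theorem~\ref{selfimprove} needs a topological construction. Let $n\geq2$, and let $\Delta$ be a triangulation of the standard $n$-simplex, with vertex set $W$. Each $w\in W$ has barycentric coordinates $w_0,\dots,w_n$, and is a \emph{boundary vertex} if one of them is zero. Let $\mu_0(w)$ be the index of a largest coordinate of $w$. A labelling $\mu:W\to\{0,\dots,n\}$ is \emph{admissible} if it agrees with $\mu_0$ on the boundary vertices. An $n$-simplex of $\Delta$ is \emph{rainbow} if it receives all $n+1$ labels.

Let $T:=\{p\in[0,1]^4:p_0+p_1+p_2+p_3=1\}$ be the standard tetrahedron, with the maximum norm. Its boundary $\partial T$ is a $2$-sphere. We use Hopf's theorem that two maps between oriented $2$-spheres are homotopic if they have the same degree \cite[Corollary~4.25]{Hatcher}.

\begin{lemma}\label{rooms}
There are compact sets $T_a\subseteq T$, indexed by the simplices $a$ of $\Delta$ of dimension $n$ or $n-1$, and for each admissible $\mu$ a compact set $\Omega_\mu\subseteq T$ and a continuous map $h_\mu:\Omega_\mu\to\partial T$, such that:
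\begin{enumerate}[(a)]
\item if $T_a\cap T_b\neq\emptyset$, then $a\subseteq b$ or $b\subseteq a$;
\item $\Omega_\mu$ contains every point that lies in no $T_\sigma$ with $\sigma$ rainbow under $\mu$;
\item $\partial T\subseteq\Omega_\mu$, and $h_\mu$ is the identity on $\partial T$; and
\item if $p\in\Omega_\mu$, and an admissible $\mu'$ agrees with $\mu$ on every simplex $a$ with $p\in T_a$, then $p\in\Omega_{\mu'}$ and $h_{\mu'}(p)=h_\mu(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a round ball $B$ in the interior of $T$. Every finite graph can be drawn in $B$ without crossings. Drawing the dual graph of $\Delta$ and thickening it gives the following sets. For each $n$-simplex $\sigma$ there is a \emph{room} $T_\sigma$, a closed ball in the interior of $B$. For each $(n-1)$-simplex $\tau$ there is a \emph{corridor} $T_\tau\subseteq B$, a solid cylinder $\mathbb{D}^2\times[0,1]$. If $\tau$ lies in two $n$-simplices, then the end discs of $T_\tau$ lie on the boundaries of their rooms. If $\tau$ lies in only one, then one end disc lies on the boundary of that room and the other lies on $\partial B$. There are no other intersections among the rooms, the corridors and $\partial B$. This gives (a). Let $\Omega_\mu$ be $T$ with the interiors of the rainbow rooms removed, which gives (b).

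Orient the $n$-simplices of $\Delta$ coherently. For a facet $\tau$ of an $n$-simplex $\sigma$, orient $\tau$ as part of $\partial\sigma$. Let $\alpha_\mu(\sigma,\tau)\in\{-1,0,1\}$ be the coefficient of the oriented simplex $[1,\dots,n]$ in the image of $\tau$ under the chain map induced by $\mu$. These are the signed doors from the proof of Sperner's lemma, and they satisfy:
\begin{enumerate}[(i)]
\item $\alpha_\mu(\sigma,\tau)=-\alpha_\mu(\sigma',\tau)$ if $\tau$ is a common facet of distinct $\sigma,\sigma'$;
\item $\sum_\tau\alpha_\mu(\sigma,\tau)=0$ if $\sigma$ is not rainbow, since the image of $\sigma$ is then the zero chain; and
\item the sum of $\alpha_\mu(\sigma,\tau)$ over all $\tau$ on the boundary of $\Delta$ is $1$, for a suitable orientation of $\Delta$.
\end{enumerate}
Statement (iii) is the oriented form of Sperner's lemma \cite{Sperner}. It applies because $\mu=\mu_0$ on the boundary, and $\mu_0(w)=i$ implies $w_i>0$.

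Orient $T$, and give every boundary its outward orientation. Fix $o\in\partial T$. For $j\in\{-1,0,1\}$, fix a map $\gamma_j:\mathbb{D}^2\to\partial T$ of degree $j$ that sends $\partial\mathbb{D}^2$ to $o$. On a corridor $T_\tau$, put $h_\mu(z,s):=\gamma_j(z)$. Here $j$ is chosen so that, for each $n$-simplex $\sigma\supset\tau$, the degree on the end disc in $\partial T_\sigma$ is $\alpha_\mu(\sigma,\tau)$. Two rooms induce opposite orientations on the cross-section of the corridor between them, so this is consistent by (i). Send all other points of $B$ outside the interiors of the rooms to $o$. The map defined so far is continuous.

If $\sigma$ is not rainbow, then by (ii) this map has degree $0$ on $\partial T_\sigma$, so it extends over $T_\sigma$. Choose the extension to depend only on $\sigma$ and $\mu|_\sigma$. On $\partial B$ the map does not depend on $\mu$, and has degree $1$ by (iii). It therefore extends over the shell between $\partial B$ and $\partial T$, independently of $\mu$, so as to be the identity on $\partial T$. Properties (c) and (d) hold by construction.
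\end{proof}

\begin{proof}[Proof of Theorem~\ref{selfimprove}]
By Proposition~\ref{reduce}, it suffices to show that $\cG$ is $3$-reducible. Choose integers $n,D\geq2$ such that every graph in $\cG^*$ has an $(n,2,D)$-colouring. Choose $\Delta$ so fine that any two vertices at distance at most $D+2$ in its $1$-skeleton differ by less than $1/(n+1)$ in every coordinate. Apply Lemma~\ref{rooms}. For $w\in W$, let $U_w$ be the union of the sets $T_a$ with $w\in a$.

By Lemma~\ref{rooms}(a), $U_w$ and $U_{w'}$ are disjoint unless $w,w'$ are equal or adjacent. There are finitely many maps $h_\mu$, and each is uniformly continuous. So there is $\epsilon>0$ such that:
\begin{enumerate}[(i)]
\item $\dist(U_w,U_{w'})>3\epsilon$ unless $w,w'$ are equal or adjacent; and
\item $\|h_\mu(p)-h_\mu(p')\|<1/4$ whenever $p,p'\in\Omega_\mu$ and $\|p-p'\|\leq\epsilon$.
\end{enumerate}
Given $r\in\NN$, choose an integer $R\geq5\max(r,D)/\epsilon$.

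Let $G\in\cG$ and $\ell:V(G)\to\{0,1,2,3\}$. Define $f:V(G)\to T$ by
\[
\phi_i(x):=\max\bigl(0,R-\dist_G(x,\ell^{-1}(i))\bigr),\qquad f_i(x):=\frac{\phi_i(x)}{\phi_0(x)+\dots+\phi_3(x)}.
\]
The denominator is at least $R$, and each $\phi_i$ changes by at most $1$ along an edge, so $f$ changes by at most $5/R$ along an edge. Hence
\begin{equation}\label{slow}
\|f(x)-f(y)\|\leq\epsilon\quad\text{whenever }\dist_G(x,y)\leq\max(r,D).
\end{equation}
Also, $f_i(x)>0$ implies $i\in\ell(N_G^R(x))$. Our aim is to push $f$ onto $\partial T$.

For $w\in W$, let $V_w:=\{x\in V(G):\dist(f(x),U_w)\leq\epsilon\}$. A \emph{sheet over $w$} is the vertex set of a component of $G[V_w]$. Sheets over different vertices are regarded as different objects. Let $G^*\in\cG^*$ be obtained by making every sheet a clique, and take an $(n,2,D)$-colouring of $G^*$. Choose a vertex $v_K$ in each sheet $K$. Call sheets $K,K'$ \emph{equivalent} if $v_K$ and $v_{K'}$ are joined by a monochromatic $2$-walk in $G^*$. If two sheets share a vertex, then their chosen vertices are at distance at most $2$ in $G^*$. So the sheets containing any one vertex lie in at most $n$ equivalence classes.

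\textbf{Claim 1:} If sheets $K$ over $w$ and $K'$ over $w'$ are equivalent, then $w,w'$ are at distance at most $D+1$ in the $1$-skeleton of $\Delta$.

Take a path of length at most $D$ from $v_K$ to $v_{K'}$ in $G^*$. List $K$, then a sheet containing each successive edge of the path that is not in $G$, and then $K'$. The list has at most $D+2$ terms, and consecutive terms are at distance at most $D$ in $G$. By \eqref{slow} and (i), consecutive terms lie over equal or adjacent vertices. This proves the claim.

Choose one representative sheet in each equivalence class. Label a sheet $K$ over $w$ as follows. If $w$ is a boundary vertex, put $\mu(K):=\mu_0(w)$. Otherwise put $\mu(K):=\mu_0(w')$, where the representative of the class of $K$ lies over $w'$. For $x\in V(G)$, define an admissible labelling $\mu_x$ of $W$: if $x\in V_w$, then $\mu_x(w)$ is the label of the sheet over $w$ containing $x$, and otherwise $\mu_x(w):=\mu_0(w)$.

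\textbf{Claim 2:} $f(x)\in\Omega_{\mu_x}$ for every vertex $x$.

Let $\sigma$ be an $n$-simplex with $f(x)\in T_\sigma$, so that $x\in V_w$ for all $w\in\sigma$. If $\sigma$ has no boundary vertex, then its labels under $\mu_x$ come from at most $n$ equivalence classes. Otherwise $u_i=0$ for some $u\in\sigma$ and some $i$. By Claim~1, each label on $\sigma$ is $\mu_0(w')$ for some $w'$ within distance $D+2$ of $u$. Then $w'_i<1/(n+1)$, so $\mu_0(w')\neq i$. In both cases $\sigma$ is not rainbow, and the claim follows from Lemma~\ref{rooms}(b).

We may therefore define $g(x):=h_{\mu_x}(f(x))\in\partial T$. Suppose that $\dist_G(x,y)\leq r$, and consider any $w$ with $f(y)\in U_w$. By \eqref{slow}, a shortest path from $y$ to $x$ lies in $V_w$. So $x$ and $y$ are in the same sheet over $w$, and $\mu_x(w)=\mu_y(w)$. Lemma~\ref{rooms}(d) now gives $g(y)=h_{\mu_x}(f(y))$. By (ii), $\|g(x)-g(y)\|<1/4$.

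Let $\ell'(x)$ be the index of a largest coordinate of $g(x)$. For every $x$, some coordinate $g_i(x)$ is zero. Then $g_i(y)<1/4$ for all $y\in N_G^r(x)$, so the label $i$ is missing from $\ell'(N_G^r(x))$. Finally, $f_{\ell'(x)}(x)>0$: either all coordinates of $f(x)$ are positive, or $f(x)\in\partial T$ and $g(x)=f(x)$. Hence $\ell'$ is an $R$-shift of $\ell$.
\end{proof}

\section{Colourings without a Planar Fat Minor}

Here we prove the following.

\begin{theorem}\label{asdim1}
For every planar graph $H$ and every $q\in\NN$, $\asdim(\cF(H,q))\leq1$.
\end{theorem}

We first construct, in an arbitrary graph, separators whose components each run alongside many far-apart connected sets. We then show that a long component of this kind forces a fat $H$-minor.

An \emph{$s$-cut} of $G$ is a partition $(A,M,B)$ of $V(G)$ into possibly empty sets with $\dist(A,B)\geq s$. Its \emph{pieces} are the vertex sets of the components of $G[M]$. A cut $(A',M',B')$ \emph{refines} it if $A\subseteq A'$ and $B\subseteq B'$.

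\begin{lemma}\label{onelayer}
Let $w\geq2$ be an integer. Every $12w$-cut $(A,M,B)$ of a graph $G$ is refined by a $w$-cut with the following property. For each new piece $K'$, the old piece containing $K'$ contains a connected set $L$ with $w\leq\dist(x,L)<2w$ for all $x\in K'$.
\end{lemma}

\begin{proof}
Put $f(x):=\dist(x,A)$. Call $x$ \emph{central} if $3w\leq f(x)\leq9w$. For central $x$, the ball $N^{2w}(x)$ lies in a single piece.

Consider a piece $K$. If $f>7w$ throughout $K$, call all its vertices \emph{high}. Otherwise choose $o\in K$ with $f(o)\leq7w$, and put $L_0:=\emptyset$. For $j\geq1$, let $L_j$ be the vertex set of the component containing $o$ of the subgraph induced by
\[
L_{j-1}\cup\{x\in K:f(x)\leq7w\}\ \text{ if $j$ is odd},\qquad
L_{j-1}\cup\{x\in K:f(x)\geq5w\}\ \text{ if $j$ is even}.
\]
An \emph{exit} of $L_j$ is a vertex of $K\setminus L_j$ with a neighbour in $L_j$. We claim that every exit of $L_j$ has $f=7w+1$ for odd $j$, has $f=5w-1$ for even $j$, and hence lies in $L_{j+1}$. Indeed, by induction an exit of $L_j$ is not an exit of $L_{j-1}$. So it violates the inequality defining $L_j$ and has a neighbour in $L_j\setminus L_{j-1}$, which satisfies that inequality. It follows that $L_j=K$ for large $j$.

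Let $d_j(x)$ be the distance from $x$ to $L_j$ in $G[K]$. If $0<d_j(x)<2w$, then a path in $K$ of length at most $2w-2$ joins $x$ to an exit of $L_j$. The values of $f$ along this path show that $x\in L_{j+1}$ and that $x$ is central. Since $x$ is central, $d_j(x)=\dist_G(x,L_j)$.

Put $M_j:=\{x\in K:w\leq d_j(x)<2w\}$. For $x\in K\setminus\bigcup_jM_j$, let $j(x)$ be the least $j\geq1$ with $d_j(x)<w$. Then $d_i(x)\geq2w$ for $1\leq i<j(x)$. Call $x$ \emph{low} if $j(x)$ is odd, and \emph{high} if $j(x)$ is even. With $j=j(x)$, the vertex $x$ is in $L_j\setminus L_{j-1}$ or within distance $w-2$ of an exit of $L_j$. So low vertices have $f\leq8w$, and high vertices have $f\geq4w$.

Do this in every piece. Form $A'$ by adding the low vertices to $A$, form $B'$ by adding the high vertices to $B$, and let $M'$ be the rest. Suppose that $x\in A'$ and $y\in B'$ are at distance less than $w$. Then $3w<f(x)\leq8w$, so $x$ is central and a shortest path from $x$ to $y$ lies in one piece $K$. Thus $x$ is low and $y$ is high. For $j:=\min(j(x),j(y))$ we get $|d_j(x)-d_j(y)|>w$, a contradiction. So $(A',M',B')$ is a $w$-cut.

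Within an old piece, if $i<j$ then $M_i\subseteq L_j$, so no edge joins $M_i$ to $M_j$. Each new piece therefore lies in a single $M_j$, and $L:=L_j$ is as required.
\end{proof}

\begin{corollary}\label{layers}
Let $k,\lambda\geq2$ be integers and $\kappa:=12^k$. Every $\kappa\lambda$-cut is refined by a $\lambda$-cut with the following property. For each piece $K$ there are connected sets $L_1,\dots,L_k$, pairwise at distance at least $\lambda$, with $\dist(x,L_i)\leq\kappa\lambda$ for all $i$ and all $x\in K$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{onelayer} successively with $w_i:=12^{k-i}\lambda$ for $i=1,\dots,k$. A final piece $K$ lies in nested pieces $K_0\supseteq K_1\supseteq\dots\supseteq K_k=K$. We obtain connected sets $L_i\subseteq K_{i-1}$ with $w_i\leq\dist(x,L_i)<2w_i$ for all $x\in K_i$. If $i<j$, then $L_j\subseteq K_i$, so $\dist(L_i,L_j)\geq\lambda$.
\end{proof}

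We build fat models one vertex at a time. An \emph{$s$-skeleton} of a graph $J$, where $s\in\NN$, is an $s$-fat model in which each $X_{uv}$ is a path of length exactly $s$ from $X_u$ to $X_v$. It is then a shortest path between these branch sets.

To \emph{trim} an $s$-skeleton to length $t\leq s$, replace each such path by a subpath of length $t$, and add the two remaining end segments to the corresponding branch sets. The result is a $t$-skeleton. Indeed, two sets that are required to be far apart come from old sets at distance at least $s$, except on the two sides of one trimmed path. There the distance is at least $t$, because the old path was shortest.

\begin{lemma}\label{addvertex}
Let $s=10t$ with $t\in\NN$, let $(X_a)$ be an $s$-skeleton of $J$ in $G$, and let $Q$ be a path in $G$ from $X_u$ to $X_v$. Let $W\subseteq V(J)$ contain every $y$ with $\dist(X_y,Q)\leq2s$, and suppose that $u,v$ are in different components of $J[W]$. Then $G$ has a $t$-skeleton $(X'_a)$ of a graph obtained from $J$ by adding a vertex $z$ with two neighbours, in different components of $J[W]$. Moreover, $X'_z\subseteq V(Q)$, and $X_y\subseteq X'_y\subseteq N^s(X_y)$ for all $y\in V(J)$.
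\end{lemma}

\begin{proof}
Let $U_1$ be the union of the sets $X_a$ over the vertices and edges of the component of $J[W]$ containing $u$. Let $U_2$ be the corresponding union for all other components of $J[W]$. Then $\dist(U_1,U_2)\geq s$. Every remaining $X_a$ lies within distance $s$ of a branch set $X_y$ with $y\notin W$, and so is at distance more than $s$ from $Q$.

Let $b_2$ be the first vertex of $Q$ within distance $t$ of $U_2$, and let $b_1$ be the last vertex before $b_2$ within distance $t$ of $U_1$. Let $X'_z$ be the subpath of $Q$ from $b_1$ to $b_2$. It is at distance at least $t$ from the whole skeleton. For $i=1,2$, we have $\dist(b_i,U_i)=t$; take a path $P_i$ of length $t$ from $b_i$ to some $a_i\in U_i$. Then $\dist(P_1,P_2)\geq s-2t\geq t$.

Each path of the skeleton contains at most one of $a_1,a_2$. Trim each path to a half whose interior contains neither. In the resulting $5t$-skeleton, $a_i$ lies in the branch set of a vertex $y_i$, where $y_1,y_2$ belong to different components of $J[W]$. Now trim each path to its middle fifth. In the resulting $t$-skeleton, $a_i$ is at distance at least $2t$ from every set other than the branch set of $y_i$. So $P_i$ is at distance at least $t$ from all those sets. Add $X'_z$, and use $P_i$ for the edge $zy_i$.
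\end{proof}

We use two standard facts. For every planar $H$, all graphs of sufficiently large treewidth have an $H$-minor \cite{RS5}. A \emph{bramble} is a family of connected sets, any two of which intersect or are joined by an edge. If a graph has a bramble that cannot be hit by fewer than $k$ vertices, then its treewidth is at least $k-1$ \cite{ST}.

\begin{lemma}\label{grid}
For every planar graph $H$ there is $k\geq2$ such that, for all $q,\kappa\in\NN$ and all sufficiently large $\lambda\in\NN$, the following holds. Let $G$ have connected sets $L_1,\dots,L_k$ pairwise at distance at least $\lambda$, and vertices $x_1,\dots,x_k$ pairwise at distance at least $3\kappa\lambda$, with $\dist(x_j,L_i)\leq\kappa\lambda$ for all $i,j$. Then $H$ is a $q$-fat minor of $G$.
\end{lemma}

\begin{proof}
Choose $k\geq2$ so that treewidth at least $k-1$ forces an $H$-minor. Put $\delta:=\lfloor\lambda/20\rfloor\geq\lambda/40$. Let $P_j$ be a union of $k$ shortest paths, one from $x_j$ to each $L_i$. The sets $P_j$ are pairwise at distance at least $\lambda$. Let $Y_j$ be a maximal set of vertices of $P_j$ pairwise at distance at least $\delta$, and let $Y:=\bigcup_jY_j$. Then $|Y|\leq\nu:=k^2(40\kappa+1)$. For all $i,j$, choose $y_{ij}\in Y_j$ within distance $\delta$ of $L_i$.

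We list some paths of $G$, called \emph{demands}. For each $j$ and each pair of vertices of $Y_j$ at distance less than $2\delta$, take a shortest path between them; these are the \emph{short demands for $j$}. Since $P_j$ is connected and $Y_j$ is maximal, these pairs form a connected graph on $Y_j$. For each $i$ and each $j\geq2$, take a path from $y_{i1}$ to $y_{ij}$ in $N^\delta(L_i)$; these are the \emph{long demands for $i$}. There are at most $p:=\nu^2+k^2$ demands.

Put $s_0:=q\cdot10^{\nu2^p}$. This does not depend on $\lambda$, so we may assume $\delta\geq s_0$. The singletons of $Y$ form an $s_0$-skeleton of the edgeless graph $J$ on $Y$. We enlarge $J$ by processing the demands in turn, with all short demands first.

To process a demand $Q$ with ends $u,v$, let $s$ be the current parameter, and let $W$ consist of the vertices $y$ with $\dist(X_y,Q)\leq2s$. While $u,v$ are in different components of $J[W]$, apply Lemma~\ref{addvertex} and add the new vertex to $W$. The hypothesis on $W$ persists, since $2t+s\leq2s$. Each application reduces the number of components of $J[W]$. When we stop, record a path $J_Q$ from $u$ to $v$ in $J[W]$. One demand at most doubles $|V(J)|$, so there are fewer than $\nu2^p$ applications in total. Thus the final graph $J$ is a $q$-fat minor of $G$.

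The \emph{core} of a vertex of $J$ is its branch set at the time of its creation. A core is a single vertex of $Y$ or a subpath of a demand. A branch set never extends further than $s_0+s_0/10+\dots\leq2\delta$ from its core. Hence every vertex of $J_Q$ has its core at distance at most $4\delta$ from $Q$.

Let $C_j$ consist of $Y_j$ and the vertices of the paths $J_Q$ over the short demands for $j$. Let $R_i$ consist of the vertices of the paths $J_Q$ over the long demands for $i$. These sets are connected in $J$, and $y_{ij}\in R_i\cap C_j$.

A vertex of $C_j$ was created before any long demand was processed. Its core therefore has weak diameter at most $2\delta$, and is at distance at most $5\delta$ from $P_j$. As $12\delta<\lambda$, the sets $C_j$ are pairwise disjoint. A vertex of $R_i$ has its core at distance at most $5\delta$ from $L_i$. This core has weak diameter at most $2\delta$ or is contained in some $N^\delta(L_{i'})$. In either case it is that close to only one of $L_1,\dots,L_k$, so the sets $R_i$ are pairwise disjoint too.

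The sets $R_i\cup C_j$ form a bramble, and any set of fewer than $k$ vertices misses some $R_i$ and some $C_j$. So $J$ has treewidth at least $k-1$, and has an $H$-minor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{asdim1}]
By Theorem~\ref{finite} and Proposition~\ref{reduce}, it suffices to show that $\cF(H,q)$ is $2$-reducible. Take $k$ from Lemma~\ref{grid}, and put $\kappa:=12^k$. Given $r\in\NN$, choose $\lambda>4r$ large enough for Lemma~\ref{grid}, and put $R:=3k\kappa\lambda$.

Let $G\in\cF(H,q)$ and $\ell:V(G)\to\{0,1,2\}$. Put $A:=\ell^{-1}(0)$ and $B:=\{x:\dist(x,A)\geq\kappa\lambda\}$. These sets define a $\kappa\lambda$-cut; refine it to $(A',M',B')$ by Corollary~\ref{layers}. Every piece of the new cut has weak diameter less than $R$. Otherwise, being connected, it contains vertices at distances $0,3\kappa\lambda,\dots,3(k-1)\kappa\lambda$ from one of its vertices, and Lemma~\ref{grid} gives a $q$-fat $H$-minor.

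Choose a vertex $v_K$ in each piece $K$, and define
\[
\ell'(x):=\begin{cases}
0&\text{if }\dist(x,A')\leq2r,\\
\ell(v_K)&\text{if }\dist(x,A')>2r\text{ and $x$ lies in the piece $K$},\\
\ell(x)&\text{if }x\in B'.
\end{cases}
\]
The label is nonzero in the last two cases. In the first case $x\notin B$, so $\dist(x,A)<\kappa\lambda$. Hence $\ell'$ is an $R$-shift of $\ell$. Suppose that a ball $N^r(x)$ carries both a zero and a nonzero label under $\ell'$. Then each of its vertices is at distance more than $0$ and at most $4r<\lambda$ from $A'$. So the ball lies in one piece, and carries only one nonzero label. No ball of radius $r$ therefore carries all three labels.
\end{proof}

\section{Assouad--Nagata Dimension}

It remains to obtain linear control. We rescale, following the treatment of scaling-closed classes in \cite{Bonamy} and of graph powers in \cite{DHIM}.

\begin{proof}[Proof of Theorem~\ref{spaces}]
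Let $m:=2$ if $H$ is planar, and $m:=3$ otherwise. By Corollary~\ref{asdim2} and Theorem~\ref{asdim1}, there is $D$, depending only on $H$, such that every graph in $\cF(H,5)$ has an $(m,1,D)$-colouring.

The same holds for every connected locally finite graph $G$ with no $5$-fat $H$-minor. Fix a vertex $o$ and $\rho\in\NN$, and contract each component of $G-N^{2\rho}(o)$ to a vertex. The resulting graph is finite. It lies in $\cF(H,5)$, since the preimage of a fat model is a model that is at least as fat. Distances between vertices of $N^\rho(o)$ are unchanged, since a path between two of them through a contracted vertex has length more than $2\rho$. So $N^\rho(o)$, with the metric of $G$, has an $(m,1,D)$-colouring. This holds for every $\rho$, and K\H{o}nig's lemma gives such a colouring of $G$.

Now let $V$ be a maximal set of points of $X$ pairwise at distance more than $r$. For $x\in X$, choose $\pi(x)\in V$ within distance $r$ of $x$. Let $G$ be the graph on $V$ joining distinct points at distance at most $3r$. It is locally finite because $X$ is proper. Cutting a geodesic into segments of length at most $r$ shows that, for $u,v\in V$,
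\[
\dist_X(u,v)/(3r)\leq\dist_G(u,v)\leq\lceil\dist_X(u,v)/r\rceil .
\]
Sets at distance at least $5$ in $G$ are thus at distance at least $4r$ in $X$. A connected set of $G$ becomes path-connected in $X$ when we add a geodesic for each of its edges, and the added points are within distance $3r/2$ of the set. So a $5$-fat model of $H$ in $G$ would give an $r$-fat model in $X$, which is impossible as $r\geq q$.

Take an $(m,1,D)$-colouring of $G$, and give $x\in X$ the colour of $\pi(x)$. The map $\pi$ sends $r$-walks in $X$ to $1$-walks in $G$. This is therefore an $(m,r,(3D+2)r)$-colouring of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{hadwiger}]
Let $G$ be a finite or locally finite graph with no $q$-fat $H$-minor, where $q\in\NN$. We may colour components separately, so assume $G$ is connected. Let $X$ be the proper geodesic space obtained by viewing edges as unit segments. Replace each set of a fat model in $X$ by the vertices within distance $1/2$ of one of its points. This gives a model in $G$ and loses at most $1$ in fatness, so $X$ has no $(q+1)$-fat $H$-minor.

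With $m$ as above, Theorem~\ref{spaces} gives $G$ an $(m,r,cr)$-colouring for each $r\geq q+1$. For $1\leq r<q+1$, use the colouring for $q+1$. For $r<1$, any colouring will do. Thus $G$ has an $(m,r,c(q+1)r)$-colouring for all $r>0$, which proves the upper bounds in Theorem~\ref{main}. If $H$ is not planar, then $\cF(H,q)$ contains all planar graphs, and so has dimension at least 2 by Theorem~\ref{minor}.

Corollary~\ref{hadwiger} follows for $n\geq2$, since $K_3$ is planar. For $n=1$, every component of $G$ has diameter less than $q$, and the dimension is $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{induced}]
Given a $2$-fat model of $H$, replace each $X_{uv}$ by a minimal path from $X_u$ to $X_v$, and add the interior of this path to one of the two branch sets. The result is an induced minor model of $H$. So the class is contained in $\cF(H,2)$.
\end{proof}

Theorem~\ref{spaces} also contains the bounds of \cite{Distel,Liu} for weighted graphs. View each edge as a segment whose length is its weight. A $q$-fat model in this space, for any $q>0$, gives a minor of a subdivision of the graph. Subdivision preserves the absence of a $K_t$-minor for $t\geq4$, and preserves bounded treewidth. So Theorem~\ref{spaces} applies at every scale $r$, with $q=r$ and with $H$ a clique or a grid respectively.

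\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{Abrishami} T. Abrishami, M. Bria\'nski, J. Davies, X. Du, J. Masa\v{r}\'ikov\'a, P. Rz\k{a}\.zewski and B. Walczak. Burling graphs in graphs with large chromatic number. \emph{Proc.\ SODA}, 2026.

\bibitem{ABBD} S. Albrechtsen, M. Bonamy, R. Bourneuf and J. Davies. The coarse Erd\H{o}s--P\'osa theorem. arXiv:2609.29414, 2026.

\bibitem{AD} S. Albrechtsen and J. Davies. Counterexample to the conjectured coarse grid theorem. arXiv:2508.15342, 2025.

\bibitem{Bonamy} M. Bonamy, N. Bousquet, L. Esperet, C. Groenland, C.-H. Liu, F. Pirot and A. Scott. Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces. \emph{J. Eur. Math. Soc.} 26:3739--3791, 2024.

\bibitem{DHIM} J. Davies, R. Hickingbotham, F. Illingworth and R. McCarty. Fat minors cannot be thinned (by quasi-isometries). arXiv:2405.09383, 2024.

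\bibitem{Distel} M. Distel. Proper minor-closed classes of graphs have Assouad--Nagata dimension 2. arXiv:2308.10377, 2023.

\bibitem{FP} K. Fujiwara and P. Papasoglu. Asymptotic dimension of planes and planar graphs. \emph{Trans. Amer. Math. Soc.} 374:8887--8901, 2021.

\bibitem{GP} A. Georgakopoulos and P. Papasoglu. Graph minors and metric spaces. \emph{Combinatorica} 45, 2025. arXiv:2305.07456.

\bibitem{Gromov} M. Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric Group Theory, Vol.~2}. Cambridge University Press, 1993.

\bibitem{Hatcher} A. Hatcher. \emph{Algebraic Topology}. Cambridge University Press, 2002.

\bibitem{HIMW} R. Hickingbotham, F. Illingworth, P. Micek and B. Walczak. Asymptotic dimension of graphs excluding an induced or fat minor. arXiv:2610.22495, 2026.

\bibitem{HW} W. Hurewicz and H. Wallman. \emph{Dimension Theory}. Princeton University Press, 1941.

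\bibitem{KPR} P. Klein, S. Plotkin and S. Rao. Excluded minors, network decomposition, and multicommodity flow. \emph{Proc.\ STOC}, 682--690, 1993.

\bibitem{Lee} J. R. Lee. Separators in region intersection graphs. \emph{Proc.\ ITCS}, 2017.

\bibitem{Liu} C.-H. Liu. Assouad--Nagata dimension of minor-closed metrics. arXiv:2308.12273, 2023.

\bibitem{RS5} N. Robertson and P. Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B} 41:92--114, 1986.

\bibitem{ST} P. Seymour and R. Thomas. Graph searching and a min-max theorem for tree-width. \emph{J. Combin. Theory Ser. B} 58:22--33, 1993.

\bibitem{Sperner} E. Sperner. Neuer Beweis f\"ur die Invarianz der Dimensionszahl und des Gebietes. \emph{Abh. Math. Sem. Univ. Hamburg} 6:265--272, 1928. For the oriented form, see A. B. Brown and S. S. Cairns, Strengthening of Sperner's lemma applied to homology theory, \emph{Proc. Nat. Acad. Sci. USA} 47:113--114, 1961.

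\bibitem{Walsh} J. J. Walsh. Monotone and open mappings on manifolds. I. \emph{Trans. Amer. Math. Soc.} 209:419--432, 1975.

\end{thebibliography}

\end{document}
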